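# Zero-cycles and rational $K$-cohomology of regular arithmetic schemes

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We show that Bloch's formula for zero-cycles fails for regular schemes, even modulo torsion: there is a regular scheme $X$ of dimension $4$, projective and flat over a ring $\mathbb Z[1/M]$, such that $CH_0(X)$ is a torsion group and $H^4(X,\mathcal K_4)$ is not. For each $n\ge 3$ we also construct a blow-up of a projective space over $\mathbb Z$ along a regular center for which the kernel of $H^n(X,\mathcal K_n)\to CH^n(X)$ is not torsion. The dimension $4$ and the bound $n\ge 3$ are optimal.

## 1. Introduction

Let $X$ be a regular, separated, noetherian scheme of finite Krull dimension. Let $\mathcal K_n$ be the Zariski sheaf associated to the presheaf $U\mapsto K_n(U)$ of Quillen $K$-groups. It maps to the *Gersten complex*
$$\bigoplus_{x\in X^{(0)}} i_{x*}K_n(\kappa(x))\to\bigoplus_{x\in X^{(1)}} i_{x*}K_{n-1}(\kappa(x))\to\cdots\to\bigoplus_{x\in X^{(n)}} i_{x*}\mathbb Z .$$
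The kernel $\mathcal K_n^{\rm nr}$ of the first arrow is the *unramified* $K$-sheaf. The terms of the complex are flasque, and the $n$-th cohomology group of its global sections is the Chow group $CH^n(X)$. Thus we have homomorphisms
$$\gamma_n:H^n(X,\mathcal K_n)\to CH^n(X),\qquad \gamma_n^{\rm nr}:H^n(X,\mathcal K^{\rm nr}_n)\to CH^n(X).$$

**1.1. Bloch's formula.** This is the assertion that $\gamma_n$ is an isomorphism. It follows from Gersten's conjecture for the local rings of $X$. That conjecture was recently disproved in mixed characteristic (see [O1] and [O2]), so one is led to ask whether the formula survives in its weaker forms. One can tensor with $\mathbb Q$, assume that $X$ is projective, consider only zero-cycles, or replace $\mathcal K_n$ by $\mathcal K_n^{\rm nr}$. The first theorem gives a negative answer even when all four concessions are made at once.

**1.2. Theorem.** *Let $d\ge 4$ be even. There exist an integer $M\ge 1$ and a regular, integral scheme $X$ of dimension $d$, quasi-projective and flat over $\mathbb Z[1/M]$, with the following properties:*

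**(a)** *the group $CH^d(X)=CH_0(X)$ is torsion;*

**(b)** *the group $H^d(X,\mathcal K_d)$ has an element whose image in $H^d(X,\mathcal K_d^{\rm nr})$ has infinite order;*

**(c)** *if $d=4$, then $X$ is projective over $\mathbb Z[1/M]$.*

The second theorem treats every codimension $n\ge3$, over the whole of $\operatorname{Spec}\mathbb Z$.

**1.3. Theorem.** *Let $n\ge 3$. There exists a regular closed subscheme $W$ of a projective space $\mathbb P^N_{\mathbb Z}$ such that, for the blow-up $X$ of $\mathbb P^N_{\mathbb Z}$ along $W$, the kernel of $\gamma_n$ has an element of infinite order. If $n$ is even, the same holds for $\gamma_n^{\rm nr}$.*

Together with Soulé's results on Adams operations (see Proposition 2.5), these theorems determine the range in which the rational formula holds.

**1.4. Corollary.** **(a)** *The map $\gamma_n\otimes\mathbb Q$ is an isomorphism for all regular $X$ if and only if $n\le 2$.*

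**(b)** *It is an isomorphism for all $n$ and all regular $X$ of dimension at most $d$ if and only if $d\le 3$.*

**(c)** *The smallest $n$ for which $\gamma^{\rm nr}_n\otimes\mathbb Q$ can fail to be an isomorphism is $4$.*

For varieties over a field the formula is due to Bloch [Bl] when $n=2$ and to Quillen [Q, §7] in general. Panin's theorem [P] extends it to all regular schemes over a field. For smooth, and for geometrically regular, schemes over a discrete valuation ring, see [GL] and [Sk]. Krishna and Rathore proved it for $n=2$ on regular three-dimensional models whose reduced special fibre has simple normal crossings [KR, Thm. 1.3]; see also [L, Thm. 3.1] on the Gersten complex for $K_2$. Theorem 1.2 contrasts with the theory of Kato and Saito [KS], in which the top Nisnevich cohomology of the *Milnor* $K$-sheaf of a regular scheme, proper and flat over $\mathbb Z$, is finite.

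The closest earlier works are the local counterexamples of Feld [F], with finite coefficients, and of OpenAI [O1], [O2], with integral coefficients. We take from [F] and [O1] the idea of pushing forward a $K$-class of a ring of integers from a horizontal divisor and detecting it by divisor classes after an extension of constants. A cuspidal model like that of Section 4 occurs in [F]. Those results concern $K$-groups of local rings, and [O1] leaves the rational case open even there.

Here we use the archimedean regulator, and we arrange for the support of the class to have Zariski cohomology in a high degree. The zero-cycle counterexample is then the value of a differential in the Brown–Gersten spectral sequence. The link between non-Cartier divisors and higher Zariski cohomology in Lemma 3.1 is in the spirit of [G2, §1].

Section 2 collects the results we quote and two elementary lemmas. Section 3 proves a non-vanishing criterion. Sections 4 and 5 apply it to prove Theorems 1.2 and 1.3.

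## 2. Preliminaries

**2.1. Notations and conventions.** Cohomology of schemes is Zariski cohomology. For a closed subset $T\subseteq X$ and an abelian group $A$, we write $A_T$ for the direct image on $X$ of the constant sheaf $A$ on $T$. A global section of a sheaf $\mathcal F$ with support in $T$ defines a homomorphism $\mathbb Z_T\to\mathcal F$. Let $\bar{\mathbb Q}$ be the algebraic closure of $\mathbb Q$ in $\mathbb C$ and let $\Gamma:=\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$. We put $\mathbb R(w):=(2\pi i)^w\mathbb R$ and identify $\mathbb C/\mathbb R(w)\cong\mathbb R(w-1)$ with $\mathbb R$.

**2.2. Lemma.** *Let $T$ be a noetherian topological space.*

**(a)** *If $\dim T\le i$ and $S\subseteq T$ is closed, then $H^i(T,\mathbb Z)\otimes\mathbb Q\to H^i(S,\mathbb Q)$ is onto.*

**(b)** *Suppose that $T$ is the union of closed subsets $T_1,\dots,T_r$, and that each $T_J:=\bigcap_{j\in J}T_j$, for $J\neq\emptyset$, is a disjoint union of irreducible closed subsets. Then $H^*(T,A)$ is the cohomology of the complex whose term of degree $i$ is $\bigoplus_{|J|=i+1}H^0(T_J,A)$.*

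*Proof:* Part (a) follows from Grothendieck's vanishing theorem, applied to the kernel of $\mathbb Q_T\to\mathbb Q_S$. In (b), the sheaves $\bigoplus_{|J|=i+1}A_{T_J}$ form a resolution of $A_T$, as one checks on stalks. They are flasque. $\square$

**2.3. Lemma.** *Let $X$ be an open subscheme of an integral scheme that is projective and flat over $\mathbb Z[1/M]$. Then $CH_0(X)$ is torsion.*

*Proof:* We can assume that $X$ is projective. Each closed point lies on an integral curve that is finite and flat over $\mathbb Z[1/M]$. The normalization of this curve has finite class group. $\square$

**2.4. The spectral sequence and the regulator.** A presheaf of spectra on $X$, with homotopy sheaves $\pi_j$, has a descent spectral sequence whose first differential is
$$d_2:H^i(X,\pi_j)\to H^{i+2}(X,\pi_{j+1})$$
(see [BG]). It is natural in the presheaf. It has a version with supports in a closed subset, compatible with forgetting supports. For $K$-theory we have $\pi_j=\mathcal K_j$. For a complex of sheaves it is the hypercohomology spectral sequence.

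On a complex manifold, let $\mathbb R(w)_{\mathcal D}$ be the Deligne complex $\mathbb R(w)\to\mathcal O\to\cdots\to\Omega^{w-1}$, placed in degrees $0,\dots,w$. We use the following three theorems.

**(i)** On smooth complex varieties $Y$, the Chern character
$$ch_w:K_j(Y)\to H^{2w-j}(Y(\mathbb C),\mathbb R(w)_{\mathcal D})$$
is induced by a morphism of presheaves of spectra, and $\sum_w ch_w$ is multiplicative (see [Gi], [Be], and [BNT]).

**(ii)** Let $k\ge2$, and let $b:K_{2k-1}(\mathbb C)\to\mathbb C/\mathbb R(k)=\mathbb R$ be $ch_k$ for a point. Let $L$ be a number field. The vectors $(b(\sigma\beta))_{\sigma:L\to\mathbb C}$, for $\beta\in K_{2k-1}(O_L)$, span the real vector space of all $(f_\sigma)$ with $f_{\bar\sigma}=(-1)^{k-1}f_\sigma$ (Borel's theorem; see [Bo] and [Bu]).

**(iii)** The $K$-groups of a local ring of a smooth variety over a field inject into those of its field of fractions (see [Q, §7, Thm. 5.11]).

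The positive part of Corollary 1.4 is essentially due to Soulé. We include the deduction.

**2.5. Proposition.** *The map $\gamma_n\otimes\mathbb Q$ is an isomorphism if $n\le2$ or $\dim X\le3$. The map $\gamma^{\rm nr}_n\otimes\mathbb Q$ is an isomorphism if $n\le 3$.*

*Proof:* We tensor everything with $\mathbb Q$. Let $R$ be a regular local ring. By [So, Thm. 4], the Adams operations act on the coniveau spectral sequence of $R$, and the weights of a term $K_m(\kappa(x))$ in codimension $c$ are shifted by $c$. By [So, §2], the weights of $K_m$ of a local ring are at most $m$. For a field and $m\le2$, the only weight is $m$.

A differential $d_r$ with $r\ge2$ goes from $(c,m)$ to $(c+r,m-1)$. If $m\le3$, its source has weights at most $c+m$ and its target has weight $c+r+m-1$. So it vanishes. Hence the $E_2$-terms with $m\le2$ survive, and those with $c>0$ vanish because their weight exceeds $m$.

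It follows that for $n\le3$ the Gersten complex resolves $\mathcal K_n^{\rm nr}$ and that $\mathcal K_n\to\mathcal K_n^{\rm nr}$ is onto. For $n\le2$ this map is also injective. For $n=3$ its kernel has zero generic stalks, and so has no cohomology in degrees $\ge\dim X$. Finally, both sides of $\gamma_n$ vanish if $n>\dim X$. $\square$

## 3. A non-vanishing criterion

In this Section, $X$ is a regular, integral scheme, quasi-projective and flat over $\mathbb Z$. Let $\rho:X(\mathbb C)\to X$ be the natural continuous map and let $\mathcal H^j:=R^j\rho_*\mathbb R$. Thus $\mathcal H^j$ is associated to $U\mapsto H^j(U(\mathbb C),\mathbb R)$. These are sheaves on the whole of $X$, including the fibres of positive characteristic.

Let $\mathcal Div$ be the flasque sheaf $U\mapsto\operatorname{Div}(U_{\bar{\mathbb Q}})\otimes\mathbb R$. Let $\mathcal N\subseteq\mathcal H^2$ be its image under the cycle class map.

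**3.1. Lemma.** *Let $\mathcal G$ be the constant sheaf whose value is the generic stalk of $\mathcal H^1$.*

**(a)** *There is an exact sequence $0\to\mathcal H^1\to\mathcal G\to\mathcal Div\to\mathcal N\to0$.*

**(b)** *For $i\ge1$, the composite $H^i(X,\mathcal N)\to H^i(X,\mathcal H^2)\xrightarrow{d_2}H^{i+2}(X,\mathcal H^1)$ is an isomorphism.*

*Proof:* Take the direct limit, over proper closed subsets $Z$ of $X$, of the localization triangles for $Z(\mathbb C)\subset X(\mathbb C)$. We get a triangle
$$\mathcal A\to R\rho_*\mathbb R\to\mathcal C$$
in which the cohomology sheaves of $\mathcal C$ are constant, with values the generic stalks of the $\mathcal H^j$. As $X(\mathbb C)$ is a manifold, $\mathcal A$ has no cohomology in degrees less than $2$, and $H^2(\mathcal A)=\mathcal Div$. The long exact sequence gives (a).

It also gives $\mathcal H^0=H^0(\mathcal C)$. Hence $\tau_{\ge1}R\rho_*\mathbb R$ is the cone of a morphism $(\tau_{\ge1}\mathcal C)[-1]\to\mathcal A$ between complexes with no cohomology below degree $2$. Applying $\tau_{\le2}$ to both, we obtain a morphism
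$$[\mathcal G\to\mathcal Div]\to\tau_{\ge1}R\rho_*\mathbb R ,$$
where the complex on the left lies in degrees $1$ and $2$. It induces the identity on $\mathcal H^1$ and the inclusion $\mathcal N\to\mathcal H^2$.

So the composite in (b) is the differential $d_2$ of the complex on the left. Up to sign, this is the iterated connecting map of (a). It is bijective for $i\ge1$ because $\mathcal G$ and $\mathcal Div$ are flasque. $\square$

For the rest of this Section we make the following assumption.

**(H)** *The variety $X_{\mathbb Q}$ is projective and geometrically connected, and the $\Gamma$-module*
$$V:=NS(X_{\bar{\mathbb Q}})_{\mathbb Q}\big/NS(X_{\bar{\mathbb Q}})_{\mathbb Q}^{\Gamma}$$
*is non-zero and irreducible over $\mathbb Q$.*

For $z\in X$, let $B_z\subseteq NS(X_{\bar{\mathbb Q}})_{\mathbb Q}$ be spanned by the prime divisors of $X_{\bar{\mathbb Q}}$ that miss $U_{\bar{\mathbb Q}}$ for some open neighborhood $U$ of $z$. Let $S$ be the set of points $z$ for which $B_z$ is a proper subspace.

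**3.2. Lemma.** *The set $S$ is closed and $\mathcal N=(V\otimes\mathbb R)_S$.*

*Proof:* The kernel of $H^2(X(\mathbb C),\mathbb R)\to H^2(U(\mathbb C),\mathbb R)$ is spanned by the classes of the prime divisors that miss $U_{\bar{\mathbb Q}}$. Thus $\mathcal N$ is a quotient of the constant sheaf $NS(X_{\bar{\mathbb Q}})_{\mathbb R}$, and its stalk at $z$ is the quotient by $B_z\otimes\mathbb R$.

The subspace $B_z$ is stable under $\Gamma$. It contains the invariant classes. Indeed, a multiple of such a class comes from a line bundle on $X_{\mathbb Q}$, which extends to the regular scheme $X$ and is trivial near $z$.

By (H), the sheaf $\mathcal N$ is therefore a quotient of the constant sheaf $V\otimes\mathbb R$, with stalk $V\otimes\mathbb R$ on $S$ and $0$ elsewhere. So $S$ is the support of a global section, and the Lemma follows. $\square$

**3.3. Theorem.** *Let $k\ge2$, and assume that $(-1)^{k-1}$ is an eigenvalue of complex conjugation on $V$. Let $D$ be a prime divisor of $X_{\bar{\mathbb Q}}$ with non-zero class in $V$, and let $Z$ be the closure of its image in $X$. Then there exist a finite union $T\supseteq S$ of closed fibres of $Z\to\operatorname{Spec}\mathbb Z$ and a homomorphism $a:\mathbb Z_T\to\mathcal K_{2k-1}$ with the following property.*

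*If $i\ge1$ and $c\in H^i(T,\mathbb Z)$ has non-zero image in $H^i(S,\mathbb Q)$, then the classes*
$$a_*c\in H^i(X,\mathcal K_{2k-1}),\qquad d_2(a_*c)\in H^{i+2}(X,\mathcal K_{2k})$$
*have infinite order. So does the image of the second class in $H^{i+2}(X,\mathcal K^{\rm nr}_{2k})$.*

*Proof:* Let $L\subset\bar{\mathbb Q}$ be a number field over which $D$ is defined. Let $\bar D$ be the closure of $D$ in $X\otimes O_L$, and let $f:\bar D\to X$ be the finite projection. For $\beta\in K_{2k-1}(O_L)$, put
$$\alpha:=f_*(\beta|_{\bar D})\in G_{2k-1}(X)=K_{2k-1}(X).$$
This class vanishes on $X\setminus Z$. By 2.4 (iii), it also vanishes in each local ring of $X_{\mathbb Q}$. So the support of the corresponding section of $\mathcal K_{2k-1}$ lies in a finite union $T$ of closed fibres of $Z$. The section defines $a$.

We now choose $\beta$. By flat base change and the projection formula, the image of $\alpha$ in $K_{2k-1}(X_{\mathbb C})$ is $\sum_\sigma[\mathcal O_{D_\sigma}]\cdot\sigma\beta$, where $\sigma$ runs through the embeddings of $L$. By 2.4 (i), up to a universal non-zero factor, $ch_{k+1}(\alpha)$ is the image of
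$$\nu:=\sum_\sigma b(\sigma\beta)[D_\sigma]$$
under $H^2(X(\mathbb C),\mathbb C/\mathbb R(k+1))\to H^3(X(\mathbb C),\mathbb R(k+1)_{\mathcal D})$.

By 2.4 (ii), as $\beta$ varies, the real span of the classes $\nu$ contains all the classes $[D_\sigma]+(-1)^{k-1}[D_{\bar\sigma}]$. The $[D_\sigma]$ span $V$ by (H). The hypothesis on complex conjugation therefore lets us choose $\beta$ such that $\nu\ne0$ in $V\otimes\mathbb R$.

Put $w:=k+1\ge3$. The holomorphic Poincaré lemma gives a triangle
$$(\mathbb C/\mathbb R(w))[-1]\to\mathbb R(w)_{\mathcal D}\to\Omega^w_{\rm closed}[-w].\tag{1}$$
It yields an isomorphism $\mathcal H^1\cong R^2\rho_*\mathbb R(w)_{\mathcal D}$ and an injection $\mathcal H^2\hookrightarrow R^3\rho_*\mathbb R(w)_{\mathcal D}$. Hence $ch_w$ induces homomorphisms
$$r:\mathcal K_{2k}\to\mathcal H^1,\qquad r':\mathcal K_{2k-1}\to R^3\rho_*\mathbb R(w)_{\mathcal D}.$$
The section $r'(\alpha)$ is a non-zero multiple of the section $\nu$ of $\mathcal N$, whose support is $S$ by Lemma 3.2. Thus $S\subseteq T$. Moreover, up to that factor, $r'\circ a$ is the composite
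$$\mathbb Z_T\to\mathbb Z_S\xrightarrow{\ \nu\ }\mathcal N\to\mathcal H^2\to R^3\rho_*\mathbb R(w)_{\mathcal D}.$$

The differential $d_2$ commutes with $ch_w$ and with the first arrow of (1). Therefore $r_*d_2(a_*c)$ is a non-zero multiple of the image of
$$c|_S\otimes\nu\in H^i(S,\mathbb Q)\otimes V\otimes\mathbb R=H^i(X,\mathcal N)$$
under the isomorphism of Lemma 3.1 (b). It is thus a non-zero element of a real vector space. So $d_2(a_*c)$ and $a_*c$ have infinite order.

It remains to check that $r$ factors through $\mathcal K_{2k}^{\rm nr}$. The generic stalk of $r$ defines a map $\mathcal K_{2k}^{\rm nr}\to\mathcal G$. By the localization sequence, a section of $\mathcal K_{2k}^{\rm nr}$ over $U$ lifts to $K_{2k}(\mathcal O_{X,z})$ for each codimension one point $z$ of $U_{\mathbb Q}$. Its image in $\mathcal Div(U)$ therefore vanishes. By Lemma 3.1 (a), its image in $\mathcal G$ lies in $\mathcal H^1$. $\square$

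## 4. Proof of Theorem 1.2

We take an ample divisor in the product of two elliptic curves and a projective space. The first curve has cuspidal reduction at a prime $p$, and we prescribe the fibre of the divisor over the cusp.

**4.1. The construction.** Let $E_\tau\subset\mathbb P^2$ be the cubic $x_2^2x_0=x_1^3+\tau x_0^3$. Put $x:=x_1/x_0$ and $y:=x_2/x_0$, and let $e$ be the point $x=y=0$. It is the cusp of $E_0$. Let $Y:=E_1\times\mathbb P^{d-2}$, which is smooth over $\mathbb Z[1/6]$ of relative dimension $d-1$.

Choose general sections $G_1,\dots,G_d$ of $\mathcal O(1,1)$ on $Y_{\mathbb Q}$. Let $Y_J$ be the common zero locus of the $G_j$ with $j\in J$. By Bertini's theorem:

**(i)** The divisor of $F:=G_1\cdots G_d$ has simple normal crossings. The scheme $Y_J$ is geometrically irreducible if $|J|\le d-2$, finite and non-empty if $|J|=d-1$, and empty if $|J|=d$.

Next choose general sections $F_1,F_2$ of $\mathcal O(d,d)$, and put
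$$s:=x_0F+x_1F_1+x_2F_2 .$$
These sections $s$ span a linear system on $\mathbb P^2\times Y_{\mathbb Q}$ with no base points outside $\{e\}\times Y_{\mathbb Q}$. So we can also assume:

**(ii)** The locus $F_1=F_2=0$ meets each $Y_J$ in codimension at least $2$. In particular, it misses those of dimension at most $1$.

**(iii)** The divisors of $s$ on $(E_0\setminus\{e\})\times Y_{\mathbb Q}$ and on $E_1\times Y_{\mathbb Q}$ are smooth.

By (iii) and properness, the divisor of $s$ on $E_\tau\times Y_{\mathbb Q}$ is smooth for all but finitely many $\tau\in\mathbb Q$. Fix a prime $p\ge5$ for which it is smooth when $\tau=p$. We take $p$ so large that our sections are $p$-integral and that (i) to (iii) remain true over $\mathbb F_p$.

Let $\bar X\subset E_p\times Y$ be the divisor of $s$ over $\mathbb Z[1/M]$. Here $M$ is prime to $p$ and is chosen so that $\bar X$ is defined, and is smooth over $\mathbb Z[1/pM]$. The fibre of $E_p$ at $p$ is the cuspidal cubic, and we keep the letter $e$ for its cusp. Put
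$$S_0:=\{e\}\times V(F)_{\mathbb F_p},\qquad \Delta:=\operatorname{Sing}(S_0)\cap V(F_1,F_2),\qquad X:=\bar X\setminus\Delta .$$
If $d=4$, then $\operatorname{Sing}(S_0)$ is a union of curves $Y_J$. So $\Delta=\emptyset$ by (ii), and $X$ is projective.

The section $s$ is non-zero on the integral scheme $(E_p\times Y)_{\mathbb F_p}$. Hence $\bar X$ is flat, of dimension $d$. Its generic fibre is a smooth ample divisor, so it is geometrically connected and $\bar X$ is integral.

We check that $X$ is regular. It is smooth over $\mathbb Z[1/M]$ outside $S_0$. The local ring of $E_p$ at $e$ is regular with parameters $x,y$, because $p=y^2-x^3$. Thus $E_p\times Y$ is regular at a closed point $(e,q)$ of $S_0$. Its cotangent space there is the direct sum of the span of $x,y$ and the cotangent space of $Y_{\mathbb F_p}$ at $q$. The class of $s$ in it is
$$F_1(q)x+F_2(q)y+dF(q),$$
which is non-zero outside $\Delta$.

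**4.2. Lemma.** *The scheme $X$ satisfies (H), and complex conjugation has both eigenvalues $1$ and $-1$ on $V$.*

*Proof:* We have $\dim X_{\bar{\mathbb Q}}\ge3$. So the Grothendieck–Lefschetz theorem [G1, Exp. XII, Cor. 3.6] identifies the Picard groups of $X_{\bar{\mathbb Q}}$ and $(E_p\times Y)_{\bar{\mathbb Q}}$. Therefore
$$NS(X_{\bar{\mathbb Q}})_{\mathbb Q}=\mathbb Q^3\oplus\operatorname{Hom}(E_{p,\bar{\mathbb Q}},E_{1,\bar{\mathbb Q}})_{\mathbb Q},$$
with trivial action on $\mathbb Q^3$.

Let $u\in\bar{\mathbb Q}$ satisfy $u^6=p$. The second summand is a line over $\mathbb Q(\mu_6)$, generated by the isomorphism $\iota:(x,y)\mapsto(u^{-2}x,u^{-3}y)$. The group $\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q(\mu_6))$ acts on it through a character of order $6$, so it is irreducible over $\mathbb Q$. Complex conjugation acts antilinearly, and so has both eigenvalues. $\square$

**4.3. Lemma.** *We have $S_0\setminus\Delta\subseteq S$.*

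*Proof:* As $S$ is closed, it suffices to treat a generic point $\eta$ of $S_0$. The morphism $X\to E_p$ is smooth at $\eta$, because $F$ is a reduced equation on $Y_{\mathbb F_p}$. Each divisor $V(G_j)$ meets every fibre of $Y\to E_1$. Hence the image $P_\eta\in E_1(\kappa(\eta))$ of $\eta$ is not algebraic over $\mathbb F_p$.

Let $\psi:X_{\bar{\mathbb Q}}\to(E_1\times E_1)_{\bar{\mathbb Q}}$ be given by $\iota$ and the projection to $E_1$. Let $\mathcal P$ be the Poincaré bundle, normalized so that its restriction to $E_1\times\{P\}$ is $\mathcal O((P)-(0))$.

Assume that $\eta\notin S$. Then there exist $m\ge1$ and an open neighborhood $U$ of $\eta$ such that $\psi^*\mathcal P^m$ is algebraically equivalent to a divisor that misses $U_{\bar{\mathbb Q}}$. By the Lefschetz theorem, $\operatorname{Pic}^0(X_{\bar{\mathbb Q}})$ is pulled back through $\psi$. So for suitable $P_1,P_2\in E_1(\bar{\mathbb Q})$, the line bundle
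$$\mathcal M:=\mathcal P^m\otimes\big(\mathcal O((P_1)-(0))\boxtimes\mathcal O((P_2)-(0))\big)$$
has trivial pull-back to $U_{\bar{\mathbb Q}}$. Let $L\ni u$ be a number field over which $P_1$, $P_2$, and a trivialization are defined.

Choose a complete discrete valuation ring $\Lambda\supset O_L$ whose residue field $\kappa$ contains $\kappa(\eta)$. Let $\varpi$ be a uniformizer. Let $B$ be the $\varpi$-adic completion of
$$\Lambda[x',y']/(y'^2-x'^3-1).$$
It is a regular domain, and $\operatorname{Spec}B/\varpi=E_{1,\kappa}\setminus\{0\}$.

The rules $x\mapsto u^2x'$ and $y\mapsto u^3y'$ define a homomorphism $\mathcal O_{E_p,e}\to B$, whose reduction modulo $\varpi$ factors through $\mathbb F_p$. By formal smoothness, the composite $\mathcal O_{X,\eta}\to\kappa\to B/\varpi$ lifts to a homomorphism of $\mathcal O_{E_p,e}$-algebras $\mathcal O_{X,\eta}\to B$. We get a morphism $\operatorname{Spec}B\to U$.

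Its projection to $E_1$, together with the point $(x',y')$, defines
$$\Psi:\operatorname{Spec}B\to(E_1\times E_1)_\Lambda .$$
On the generic fibre, $\Psi$ factors through $\psi|_{U_L}$. The bundle $\mathcal M$ extends over $\Lambda$ by the same formula, and $\Psi^*\mathcal M$ is trivial over $B[1/\varpi]$. As $B$ is regular and $\varpi$ is a prime element, $\Psi^*\mathcal M$ is trivial over $B$.

Modulo $\varpi$, the morphism $\Psi$ is the inclusion of $(E_{1,\kappa}\setminus\{0\})\times\{P_\eta\}$. The Picard group of this curve is $E_1(\kappa)$, and the class of $\Psi^*\mathcal M$ in it is $mP_\eta+\bar P_1$, where $\bar P_1$ is the reduction of $P_1$. Thus $mP_\eta=-\bar P_1$. So $P_\eta$ is algebraic over $\mathbb F_p$, a contradiction. $\square$

**4.4. End of the proof.** Property (a) follows from Lemma 2.3, and (c) was checked in Subsection 4.1.

Apply Lemma 2.2 (b) to the $d$ components of $S_0\setminus\Delta$. By (i) and (ii), the resulting complex contains the cochain complex of the boundary of a $(d-1)$-simplex. The two agree in degrees less than $d-2$, and both vanish in degrees greater than $d-2$. Hence $H^{d-2}(S_0\setminus\Delta,\mathbb Q)\ne0$.

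By Lemma 4.2, Theorem 3.3 applies with $k=d/2$. Its set $T$ is a union of closed fibres of a horizontal divisor, so $\dim T\le d-2$. By Lemma 4.3 we have $S_0\setminus\Delta\subseteq S\subseteq T$. Lemma 2.2 (a) gives a class $c\in H^{d-2}(T,\mathbb Z)$ with non-zero image in $H^{d-2}(S_0\setminus\Delta,\mathbb Q)$, and therefore in $H^{d-2}(S,\mathbb Q)$. The class $d_2(a_*c)\in H^d(X,\mathcal K_d)$ proves (b). $\square$

## 5. Proof of Theorem 1.3

If $n=2k-1$ is odd, put $i:=n$. If $n=2k$ is even, put $i:=n-2$. In both cases $k\ge2$ and $i\ge 2$. Let $\delta:=(-1)^{k-1}\cdot 11$, $\theta:=\sqrt\delta$, and $L:=\mathbb Q(\theta)$. Let $\mathfrak p$ be the prime of $O_L$ over $11$.

**5.1. The construction.** The elliptic curve $X_0(11)$ has good reduction away from $11$ and split multiplicative reduction of type $I_5$ at $11$. Let $C$ be its minimal regular model over $O_L$. It is smooth away from $\mathfrak p$, and $C_{\mathfrak p}$ is a polygon of ten projective lines.

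Let $W$ be the Gross–Schoen desingularization of the $i$-fold fibre product of $C$ over $O_L$. It is obtained by blowing up components of the fibre over $\mathfrak p$, in a suitable order. The scheme $W$ is regular, projective, and flat over $O_L$. The fibre $W_{\mathfrak p}$ is a divisor with simple normal crossings, and its dual complex is a triangulation of the product of the dual graphs (see [GS, §2] and [Ko]). This product is a real torus of dimension $i$.

By Lemma 2.2 (b), there is a class $c_0\in H^i(W_{\mathfrak p},\mathbb Z)$ of infinite order. The resolution used in that Lemma shows that $c_0$ comes from cohomology with supports in the finite set $\Pi$ of points that lie on $i+1$ components.

Embed $W$ in $P:=\mathbb P^N_{\mathbb Z}$ with codimension at least $2$, and let $I$ be its ideal. Let $X$ be the blow-up along $W$. It is regular, and its exceptional divisor $E$ is a projective bundle over $W$. In particular, $E$ is an $O_L$-scheme. The graph of $E\to\operatorname{Spec}O_L$ is a prime divisor $E_+$ of $X\otimes O_L$.

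The variety $X_{\bar{\mathbb Q}}$ is the blow-up of a projective space along two disjoint, conjugate, connected subvarieties. So its Picard group is free on the hyperplane class, $E_+$, and the conjugate of $E_+$. Thus (H) holds. The line $V$ is spanned by $E_+$, and $\Gamma$ acts on it by the quadratic character of $L$. Complex conjugation acts by the sign of $\delta$, which is $(-1)^{k-1}$.

**5.2. Lemma.** *The set $\Sigma:=S\cap X_{\mathbb F_{11}}$ is contained in $E_{\mathfrak p}$. Locally over $W_{\mathfrak p}$, it is a hyperplane subbundle of $E_{\mathfrak p}$.*

*Proof:* We work over $\mathbb Z_{(11)}$. By the description of the Picard group, $z\notin S$ if and only if a positive multiple of $E_+$ is principal on $U_{\bar{\mathbb Q}}$, for some open neighborhood $U$ of $z$. By taking norms, we can replace $U_{\bar{\mathbb Q}}$ by $U_L$ here. In particular, $S\subseteq E$.

Locally on $P$, lift the function $\theta$ on $W$ to a function $t$, and put $h:=t^2-\delta\in I$. Let $\mathfrak m$ be the maximal ideal of the local ring of $P$ at a point of $W_{\mathfrak p}$. We have $t\in\mathfrak m$ and $\delta\notin\mathfrak m^2$, so $h\notin\mathfrak mI$. Hence $h$ defines a hyperplane subbundle $\Sigma'$ of $E_{\mathfrak p}$, of codimension $3$ in $X$. We show that $\Sigma=\Sigma'$.

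Let $z\in E_{\mathfrak p}$, let $R:=\mathcal O_{X,z}$, and let $f\in R$ be an equation of $E$. Write $h=fg$. Then $z\in\Sigma'$ if and only if $g$ is not a unit. The ring $R':=R\otimes O_L$ is local. In it we have
$$fg=(t-\theta)(t+\theta),\qquad E_+=V(f,t-\theta).$$
If $g$ is a unit, then $E_+=V(t-\theta)$ is principal, and $z\notin S$.

Suppose that $g$ is not a unit and that $z\notin S$. The fibre $X_{\mathbb F_{11}}$ is irreducible and generically smooth, because $E$ is flat over $\mathbb Z$. So the Cohen–Macaulay ring $R'$ is normal, and its only vertical prime divisor is the principal divisor $V(\theta)$. It follows that a positive multiple of $E_+$ is principal on $\operatorname{Spec}R'$. Thus $E_+$ is set-theoretically defined by one equation.

Now consider the closed subscheme $V(g,t+\theta)$ of $\operatorname{Spec}R'$. It is isomorphic to $\operatorname{Spec}R/(g)$, of dimension $\dim R-1$. Its intersection with $E_+$ is $\operatorname{Spec}R/(f,g,t)$, whose underlying set is the germ of $\Sigma'$. This has dimension $\dim R-3$, which contradicts Krull's principal ideal theorem. $\square$

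**5.3. End of the proof.** Apply Theorem 3.3 with $D=E_+$, so that $Z=E$. By Lemma 5.2, the set $E_{\mathfrak p}$ is one of the fibres that make up $T$. Let $c\in H^i(T,\mathbb Z)$ be the pull-back of $c_0$ on $E_{\mathfrak p}$, and zero on the other fibres.

By Lemma 5.2, the inverse image in $\Sigma$ of an irreducible closed subset of $W_{\mathfrak p}$ is irreducible. So Lemma 2.2 (b) gives $H^i(W_{\mathfrak p},\mathbb Q)\cong H^i(\Sigma,\mathbb Q)$. Hence $c$ has non-zero image in $H^i(S,\mathbb Q)$.

Suppose that $n$ is odd. Then $a_*c\in H^n(X,\mathcal K_n)$ has infinite order. As $T$ is nowhere dense, the composite of $a$ with the map to the Gersten complex is zero. Thus $\gamma_n(a_*c)=0$.

Suppose that $n$ is even. Then $\xi:=d_2(a_*c)\in H^n(X,\mathcal K_n)$ has infinite order, and so does its image in $H^n(X,\mathcal K_n^{\rm nr})$. Let $\Phi\subset E$ be the inverse image of $\Pi$. It has codimension $i+2=n$ in $X$. The class $c$ comes from cohomology with supports in $\Phi$, and therefore so does $\xi$.

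Hence $\gamma_n(\xi)$ is a linear combination of the components of $\Phi$. These lie in the image of $CH_0(W)$ under flat pull-back to $E$ followed by push-forward to $X$. By Lemma 2.3, $\gamma_n(\xi)$ is torsion. A positive multiple of $\xi$ is the required element. $\square$

**5.4. Remarks.** **(a)** The class in Theorem 1.2 is detected by $ch_{d/2+1}$. By multiplicativity, this component of the Chern character vanishes on symbols of length $d\ge4$. So no non-zero multiple of the class comes from the Milnor $K$-sheaf, and there is no conflict with [KS].

**(b)** Let $U$ be an open subscheme of the scheme $X$ of Section 4 that contains the finitely many points lying on $d-1$ components of $S_0$. Replacing $X$ by $U$ does not change the complex used in Subsection 4.4, and Lemma 3.1 applies to $U$. So the restriction of our class to $U$ still has infinite order. In particular, properties (a) and (b) of Theorem 1.2 can be achieved with $X$ affine.

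**(c)** Our proofs use the Zariski topology in Lemma 3.2. We make no claim about the Nisnevich analogue of Theorem 1.2, or about zero-cycles in odd dimension $d\ge5$.
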